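\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Nm}{N}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qp}{\Q_p}
\newcommand{\OQ}{\overline{\Q}_p}
\newcommand{\OF}{\overline{\F}_p}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ab}{\mathrm{ab}}

\title{Abelian splitting fields over $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
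\keywords{Brauer groups; abelian crossed products; $p$-adic curves; Galois cohomology}

\begin{document}

\begin{abstract}
Let $F$ be the function field of a curve over a $p$-adic field. We prove that every central simple algebra over $F$ is split by an abelian extension of $F$, with no restriction on the exponent and no assumption on roots of unity. This was known for exponents prime to $p$. We also prove Positselski's form of Bogomolov's conjecture for these fields: for every prime $\ell$, including $\ell=p$, adjoining all $\ell$-power roots of all elements of $F$ gives a field of $\ell$-cohomological dimension at most one.
\end{abstract}

\maketitle

\section{Introduction}

By class field theory, every central simple algebra over a local or global field is split by a cyclotomic extension. Over an arbitrary field $F$, the theorem of Merkurjev and Suslin \cite{ms} offers a substitute: if $F$ contains a primitive $n$-th root of unity, then every Brauer class of exponent $n$ is a sum of classes of cyclic algebras, and therefore has an abelian splitting field. Without roots of unity, the same theorem only produces a splitting field that is abelian over a cyclotomic extension of $F$.

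This leaves the following question: does every central simple algebra have a splitting field that is abelian over its centre? A positive answer would follow if Brauer groups were generated by cyclic algebras, a long-standing problem surveyed in \cite{abgv}. Generation is classical for exponents that are powers of the characteristic. For a prime exponent $\ell$, Merkurjev \cite{mer} proved it when $[F(\mu_\ell):F]\le 3$, and Matzri \cite{mat} when $\ell=5$. Belmans and Van den Bergh \cite{bv} have recently shown that all division algebras of degree $5$ are in fact cyclic.

After local and global fields, a natural class to consider is that of function fields of curves over $p$-adic fields. For such a field, Saltman \cite{sal2} proved that division algebras of prime degree $\ell\ne p$ are cyclic. Brussel, McKinnie and Tengan \cite{bmt} proved that every class of exponent prime to $p$ is a sum of two cyclic classes, so the question has a positive answer for these classes. Both works rely on the ramification being tame. For $p$-primary classes there are bounds for the index, due to Parimala and Suresh \cite{ps}, but as far as we know the existence of abelian splitting fields was open. Our main theorem answers the question for these fields in every exponent.

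\begin{theorem}\label{main}
Let $F$ be the function field of a curve over a finite extension of $\Qp$. Every central simple $F$-algebra is split by a finite abelian extension of $F$.
\end{theorem}

A companion problem concerns radical extensions. Bogomolov conjectured that if a field contains an algebraically closed subfield, then the Sylow subgroups of its absolute Galois group have free commutator subgroups. Positselski \cite{pos} proposed a stronger statement for all fields $F$ and all primes $\ell$: the field obtained by adjoining to $F$ the $\ell$-power roots of all its elements should have $\ell$-cohomological dimension at most one. Colliot-Th\'el\`ene, Ojanguren and Parimala \cite{cop} obtained a result of this kind for fraction fields of two-dimensional strictly henselian rings, away from the residue characteristic. We prove the conjecture for $p$-adic curves at every prime.

\begin{theorem}\label{mainrad}
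Positselski's conjecture holds for every algebraic extension of $\Qp(x)$ and every prime $\ell$.
\end{theorem}

We do not resolve either problem for general fields. Even for $p$-adic curves, we do not show that the $p$-primary part of the Brauer group is generated by cyclic algebras.

Section \ref{prelim} fixes some facts on characters and valuations. In section \ref{local} we reduce the vanishing of a Brauer class over an infinite extension of $\Qp(x)$ to its vanishing over henselizations (Proposition \ref{hasse}). We then show that at a $p$-adic valuation it is enough to have all $p$-power roots of unity, a perfect residue field and a $p$-divisible value group (Proposition \ref{vanishing}). Extracting roots achieves this, but does not give an abelian extension. Section \ref{abelian} contains the proof of Theorem \ref{main}, which needs two supplies of cyclic extensions. The first lifts characters from closed points of the curve. The second is an explicit family of cyclic covers of the line over $\Q$ that have the same effect on residue fields and value groups as the extraction of roots (Proposition \ref{covers}). In section \ref{radical} we prove Theorem \ref{mainrad}, deduce a freeness result and give some examples.

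\section*{Notation and conventions}

We fix a prime $p$, an indeterminate $x$ and an algebraic closure of $\Qp(x)$. It contains an algebraic closure $\OQ$ of $\Qp$, whose valuation $v_p$ is normalized by $v_p(p)=1$. We choose primitive $p^n$-th roots of unity $\zeta_n$ with $\zeta_{n+1}^p=\zeta_n$.

For a field $K$, we write $G_K$ for its absolute Galois group, $K^{\ab}$ for its maximal abelian extension and $X(K)$ for the group of continuous characters $G_K\to\Q/\Z$. The $\ell$-primary part of an abelian group $A$ is denoted by $A\{\ell\}$.

Valuations are written additively. If $v$ is a valuation on $K$, then $K_v$ denotes the \emph{henselization}, which is algebraic over $K$. The residue of an integral element $a$ is denoted by $\bar a$.

\section{Characters, cyclic algebras and valuations}\label{prelim}

This section lists the known results on which the proofs depend. Our general references are \cite{nsw,serre} for Galois cohomology and \cite{ep} for valued fields.

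For $\chi\in X(K)$ and $a\in K^\times$, we denote by $(\chi,a)\in\Br(K)$ the class of the associated cyclic algebra. It is split by the cyclic extension cut out by $\chi$.

\begin{theorem}[\cite{bmt}]\label{tame}
Let $F$ be a finite extension of $\Qp(x)$. Every element of $\Br(F)$ of order prime to $p$ is a sum of two classes of the form $(\chi,a)$.
\end{theorem}

If $\zeta_n\in K$ and $e\in K^\times$, we denote by $(e)_n\in X(K)$ the Kummer character of $e^{1/p^n}$, where $\zeta_n$ is identified with $1/p^n\in\Q/\Z$. Whenever both sides are defined, we have
\begin{equation}\label{kummer}
p\cdot(e)_{n+1}=(e)_n,\qquad \Cor_{K'/K}(e)_n=(\Nm_{K'/K}e)_n.
\end{equation}
If $\sigma$ is an automorphism of $K$ with $\sigma\zeta_n=\zeta_n^i$, then the conjugate of $(e)_n$ by $\sigma$ is $i^{-1}(\sigma e)_n$.

The next statement is Tate's theorem on traces in the cyclotomic tower.

\begin{lemma}\label{tate}
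Let $k$ be an algebraic extension of $\Qp(\mu_{p^\infty})$, let $k'/k$ be finite and let $\varepsilon>0$. There exists $c\in k'$ with $\Tr_{k'/k}(c)=1$ and $v_p(c)\ge-\varepsilon$.
\end{lemma}

\begin{proof}
The extension $k'/k$ is defined over a subfield of $k$ that is finite over $\Qp(\mu_{p^\infty})$, so we may assume that $k$ is the cyclotomic $\Z_p$-extension of a local field. By \cite[\S3.2, Proposition 9]{tate}, every element $a$ of the maximal ideal of $k$ is the trace of an integral element $c_0\in k'$. Choose $a$ with $0<v_p(a)\le\varepsilon$ and put $c=c_0/a$.
\end{proof}

A real-valued extension $v$ of $v_p$ to a rational function field $\OQ(s)$ is \emph{monomial in $s$} if
$$v\Bigl(\sum_i c_is^i\Bigr)=\min_i\bigl(v_p(c_i)+iv(s)\bigr)\qquad\text{for all }c_i\in\OQ.$$
This is the case if $v(s)\notin\Q$, and also if $v(s)=0$ and $\bar s$ is transcendental over $\F_p$. In these two situations $\OQ(s)$ has no transcendence defect over $\OQ$, and the stability theorem takes the following form.

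\begin{theorem}[{\cite[Theorem 1.1]{kuh}}]\label{stability}
Suppose that $v(s)\notin\Q$, or that $v(s)=0$ and $\bar s$ is transcendental over $\F_p$. Then $(\OQ(s),v)$ is defectless. In particular, in a finite Galois extension of $\OQ(s)$, the order of an inertia group above $v$ is the product of the ramification index and the inseparable degree of the residue extension.
\end{theorem}

\begin{definition}
A valued field of residue characteristic $p$ is \emph{saturated} if its residue field is perfect and its value group is $p$-divisible.
\end{definition}

If a torsion-free abelian group has an $\ell$-divisible subgroup with torsion quotient, then it is $\ell$-divisible. Also, algebraic extensions of perfect fields are perfect. Hence every algebraic extension of a saturated field is saturated.

\section{Brauer groups of algebraic extensions of $\Qp(x)$}\label{local}

Here we explain how to test the vanishing of a Brauer class locally, and we give a criterion for local vanishing. Two kinds of valuations are involved.

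\begin{definition}
Let $L$ be an algebraic extension of $\Qp(x)$. A valuation on $L$ is \emph{horizontal} if it is non-trivial and its restriction to $\Qp$ is trivial. It is \emph{vertical} if it is real-valued and extends the valuation $v_p$ of $\Qp$.
\end{definition}

When $L$ is finite over $\Qp(x)$, the horizontal valuations are those attached to the closed points of the corresponding smooth projective curve. Vertical valuations need not be discrete.

If $\mathcal X$ is a regular two-dimensional scheme, proper and flat over $\Z_p$, then $\Br(\mathcal X)=0$ by \cite[III, Th\'eor\`eme 3.1 and Remarque 2.5]{gro}. Together with purity in dimension two \cite[II, Proposition 2.3]{gro}, this gives the following well-known statement.

\begin{theorem}\label{groth}
Let $E$ be a finite extension of $\Qp(x)$, and let $\mathcal X$ be a regular proper model of $E$ over $\Z_p$. A non-zero element of $\Br(E)$ remains non-zero over the henselization of $E$ at some point of codimension one of $\mathcal X$.
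\end{theorem}

We pass to infinite extensions by a compactness argument of a familiar kind; compare \cite{efr}.

\begin{proposition}\label{hasse}
Let $L$ be an algebraic extension of $\Qp(x)$, and let $\alpha\in\Br(L)$ be non-zero. There is a horizontal or vertical valuation $v$ on $L$ such that $\alpha$ is non-zero in $\Br(L_v)$.
\end{proposition}

\begin{proof}
Choose a subfield $E_0\subseteq L$, finite over $\Qp(x)$, and a class $\alpha_0\in\Br(E_0)$ that restricts to $\alpha$. Let $E$ range over the finite extensions of $E_0$ in $L$. Denote by $V(E)$ the set of valuation rings $\cO$ of $E$ with $\cO\cap\Qp=\Z_p$. This is a closed subset of $\{0,1\}^E$, hence a compact Hausdorff space. Let $S(E)\subseteq V(E)$ consist of those $\cO$ for which $\alpha_0$ is non-zero over the henselization $E_\cO$.

The set $S(E)$ is non-empty. Indeed, Theorem \ref{groth} gives a discrete valuation $w$ with $\alpha_0\ne0$ over $E_w$. If $w(p)>0$, its ring lies in $S(E)$. Otherwise the residue field of $w$ is finite over $\Qp$, and we compose $w$ with the $p$-adic valuation of that field. The resulting ring $\cO$ lies in $V(E)$. A composite of henselian valuations is henselian, so $E_\cO$ embeds in $E_w$, and $\cO\in S(E)$.

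The set $S(E)$ is also closed. Suppose that $E_\cO$ splits $\alpha_0$, and let $\mathfrak m$ be the maximal ideal of $\cO$. The henselization of $\cO$ is a filtered union of localizations of standard \'etale algebras. Hence $\alpha_0$ is split by a field $E[Y]/(g)$, where $g$ is monic and irreducible and
$$g\in\cO[Y],\qquad g(0)\in\mathfrak m,\qquad g'(0)\in\cO^\times.$$
For fixed $g$, these conditions define an open neighbourhood of $\cO$ in $V(E)$. For every $\cO'$ in it, $g$ has a root in $E_{\cO'}$, so $\cO'\notin S(E)$.

For $E\subseteq E'$, restriction is a continuous map $S(E')\to S(E)$. The inverse limit of the $S(E)$ is therefore non-empty. A point of it is a valuation ring $\cO$ of $L$. Since $L_\cO$ is the union of the fields $E_{\cO\cap E}$, the class $\alpha$ is non-zero over $L_\cO$.

If $\cO[1/p]\ne L$, then $\cO[1/p]$ is the ring of a horizontal valuation $v$. If $\cO[1/p]=L$, then the radical of $p\cO$ is the smallest non-zero prime ideal of $\cO$, and the localization at it is the ring of a vertical valuation $v$. In both cases $v$ is a coarsening of $\cO$, so $L_v$ embeds in $L_\cO$.
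\end{proof}

The next proof uses Lemma \ref{tate} to remove the cohomology of the principal units. This technique is due to Tate \cite{tate}, and was applied to formal groups by Coates and Greenberg \cite{cg}. For a related use of infinitely ramified towers on the Brauer group, see \v{C}esnavi\v{c}ius \cite{ces}.

\begin{proposition}\label{vanishing}
Let $M$ be an algebraic extension of $\Qp(\mu_{p^\infty})(x)$ that is henselian for a vertical valuation $v$. If the compositum $M\OQ$ is saturated, then $\Br(M)\{p\}=0$.
\end{proposition}

\begin{proof}
Put $\widetilde M=M\OQ$, $k=M\cap\OQ$ and $G=\Gal(\widetilde M/M)\simeq G_k$. By Tsen's theorem $\Br(\widetilde M)=0$, so $\Br(M)=\rH^2(G,\widetilde M^\times)$. Let $U$ be the group of $u\in\widetilde M$ with $v(u-1)>0$. The quotient $\widetilde M^\times/U$ is an extension of the value group by the multiplicative group of the residue field. Both are uniquely $p$-divisible, so $\rH^2(G,\widetilde M^\times/U)$ has no $p$-torsion. It is thus enough to prove that $\rH^2(G,U)=0$.

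A class in this group is represented by a cocycle $z$ of $H=\Gal(Mk'/M)\simeq\Gal(k'/k)$ with values in $U\cap Mk'$, for some finite Galois extension $k'/k$. Write $z=1+y$, and let $r>0$ be a lower bound for the valuations of the values of $y$. We claim that $z$ is cohomologous to a cocycle for which $3r/2$ is such a bound.

The cocycle relation gives, for all $\sigma,\tau,\rho\in H$,
\begin{equation}\label{almost}
v\bigl(\sigma y(\tau,\rho)-y(\sigma\tau,\rho)+y(\sigma,\tau\rho)-y(\sigma,\tau)\bigr)\ge 2r.
\end{equation}
By Lemma \ref{tate}, there is $c\in k'$ of trace $1$ with $v(c)\ge-r/4$. Define
$$b(\sigma)=\sum_{\rho\in H}y(\sigma,\rho)\,\sigma\rho(c),$$
so that $v(b(\sigma))\ge3r/4$. Multiplying the expression in \eqref{almost} by $\sigma\tau\rho(c)$ and summing over $\rho$, we obtain
$$v\bigl(\sigma b(\tau)-b(\sigma\tau)+b(\sigma)-y(\sigma,\tau)\bigr)\ge 7r/4.$$
The multiplicative coboundary of $1+b$ equals $1+\sigma b(\tau)-b(\sigma\tau)+b(\sigma)$ up to terms of valuation at least $3r/2$. Dividing $z$ by this coboundary proves the claim.

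Let $N=|H|$. After finitely many steps we may assume that $r>2v(N)$. By Hensel's lemma, every $u\in Mk'$ with $v(u-1)>2v(N)$ has a unique $N$-th root $u'\in Mk'$ with $v(u'-1)>v(N)$. By uniqueness, $u\mapsto u'$ is an $H$-equivariant homomorphism. Hence $z$ is the $N$-th power of a cocycle with values in $U\cap Mk'$, and its class is trivial.
\end{proof}

\begin{remark}\label{needed}
The saturation hypothesis cannot be dropped. Let $M$ be the henselization of $\Qp^{\ab}(x)$ at the monomial valuation with $v(x)=0$, and let $\psi\in X(\Qp^{\ab})$ cut out an extension $k'$ of degree $p$. The fields $M$ and $Mk'$ have the same residue field $\OF(\bar x)$, so the norm of a unit of $Mk'$ reduces to a $p$-th power. Thus $x$ is not a norm, and $(\psi,x)\ne0$ in $\Br(M)$.
\end{remark}

\section{Abelian splitting fields}\label{abelian}

We will prove Theorem \ref{main} in the following slightly more general form.

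\begin{theorem}\label{abthm}
For every algebraic extension $F$ of $\Qp(x)$, the restriction map $\Br(F)\to\Br(F^{\ab})$ is zero.
\end{theorem}

In terms of cohomology, the theorem says that the inflation map
$$\rH^2(\Gal(F^{\ab}/F),(F^{\ab})^\times)\longrightarrow\Br(F)$$
is bijective. In terms of algebras, it says that every central simple $F$-algebra is Brauer equivalent to an abelian crossed product. Unlike for local and global fields, the group $\Br(F^{\ab})$ itself need not vanish; see Example 3 in section \ref{radical}.

The proof requires one preliminary result for each kind of valuation. The first lifts characters from a closed point. For odd $p$ it also follows from Saltman's generic cyclic extensions \cite{sal1}. We allow the order of the character to increase, which avoids the Grunwald--Wang obstruction at $p=2$.

\begin{lemma}\label{lifting}
Let $F$ be a finite extension of $\Qp(x)$, and let $w$ be a horizontal valuation on $F$ with residue field $\kappa$, viewed as the algebraic closure of $\Qp$ in $F_w$. For every $\psi\in X(\kappa)\{p\}$ there exists $\chi\in X(F)$ such that $\chi$ and $\psi$ have the same image in $X(F_w)$.
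\end{lemma}

\begin{proof}
Put $\kappa_n=\kappa(\zeta_n)$. We first check that for $n$ large enough,
\begin{equation}\label{powers}
\kappa^\times\cap(\kappa_n^\times)^{p^n}\subseteq(\kappa^\times)^{p^{n-1}}.
\end{equation}
The quotient of the left-hand side by $(\kappa^\times)^{p^n}$ is $\rH^1(\Gal(\kappa_n/\kappa),\mu_{p^n})$. This group is trivial for odd $p$ and is killed by $2$ for $p=2$; see \cite[\S9.1]{nsw}. So let $p=2$, and let $a=z^{2^n}\in\kappa^\times$ with $z\in\kappa_n$. Then $a=\pm y^{2^{n-1}}$ for some $y\in\kappa^\times$. If the sign is negative, $z^2/y$ is a primitive $2^n$-th root of unity, whence $\kappa_{n+1}=\kappa_n(\sqrt y)$. This is impossible for large $n$, because then $\kappa_{n+1}\ne\kappa_n$, while $\kappa_n$ contains all of the finitely many quadratic subextensions of $\kappa(\mu_{2^\infty})/\kappa$. This proves \eqref{powers}.

Choose $n$ such that \eqref{powers} holds and $p^{n-1}\psi=0$. By local class field theory, $\psi$ is a character of $\kappa^\times$, and by \eqref{powers} it extends to a character of $\kappa_n^\times/(\kappa_n^\times)^{p^n}$. Restriction of characters from $\kappa_n^\times$ to $\kappa^\times$ corresponds to corestriction. Hence
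$$\psi=\Cor_{\kappa_n/\kappa}(u)_n\qquad\text{for some }u\in\kappa_n^\times.$$

Let $w_1,\dots,w_m$ be the extensions of $w$ to $F_n=F(\zeta_n)$, where $w_1$ is induced by the inclusion $F_n\subseteq F_w(\zeta_n)$. By weak approximation there is $e\in F_n^\times$ with residue $u$ at $w_1$ and residue $1$ at the other $w_j$. Put $\chi=\Cor_{F_n/F}(e)_n$. Its restriction to $F_w$ is the sum over $j$ of the corestrictions of $(e)_n$ from $(F_n)_{w_j}$ to $F_w$. By Hensel's lemma, $e/u$ is a $p^n$-th power at $w_1$ and $e$ is a $p^n$-th power at the other $w_j$. The sum is therefore the image of $\psi$.
\end{proof}

The second preliminary result produces saturated fields by abelian extensions. For $t$ transcendental over $\Q$ and $n\ge1$, define
$$\chi_n(t)=\Cor_{\Q(\zeta_n,t)/\Q(t)}(1-\zeta_nt)_n\in X(\Q(t)).$$
This character is killed by $p^n$. We use the same notation for its restriction to any field containing $t$. The definition is Soul\'e's twisting of cyclotomic elements \cite{sou}, with a parameter. The behaviour at $p$ that we are about to prove is suggested by Kurihara's description of the cyclic extensions of an absolutely unramified complete field by Witt vectors \cite{kur}. Our argument is direct, and also applies to non-discrete valuations.

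\begin{proposition}\label{covers}
The characters $\chi_n$ have the following properties.
\begin{enumerate}[i)]
\item For all $n\ge1$ we have $p^{n-1}\chi_n(t)=\chi_1(t^{p^{n-1}})$.
\item Let $v$ be a valuation on $\OQ(s)$ that is monomial in $s$. Let $t=p^bs^a$ with integers $a\ge1$ and $b$, and suppose that $0\le p^{n-1}v(t)<1/2$. Then the restriction of $\chi_n(t)$ to an inertia group of $\OQ(s)$ at $v$ has order $p^n$.
\item If $F$ is a finite extension of $\Qp(x)$, then $F^{\ab}\OQ$ is saturated for every vertical valuation.
\end{enumerate}
\end{proposition}

\begin{proof}
For $n\ge1$, the norm of $1-\zeta_{n+1}t$ to $\Q(\zeta_n,t)$ is $1-\zeta_nt^p$. By \eqref{kummer} this gives $p\chi_{n+1}(t)=\chi_n(t^p)$, and i) follows by induction.

For ii), put $T=t^{p^{n-1}}$ and $r=v(T)$, so that $0\le r<1/2$. By i), we must show that $\chi_1(T)$ is non-trivial over the strict henselization of $\OQ(s)$. Over $\Q(\zeta_1,T)$, this character is the sum of the conjugates of $(1-\zeta_1T)_1$. It therefore equals $(\Theta)_1$, where
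$$\Theta=\prod_{i=1}^{p-1}(1-\zeta_1^iT)^{a_i}$$
and the $a_i$ are integers with $ia_i\equiv1\bmod p$.

The restriction of $v$ to $\OQ(T)$ is monomial in $T$. Let $K$ be the strict henselization of this field. The derivation $\partial=T\,d/dT$ of $\OQ(T)$ does not decrease the valuation of any polynomial, so it preserves the valuation ring. It then preserves the valuation ring of $K$ as well, since that is a union of localizations of \'etale algebras. Every element of $K^\times$ is the product of a constant, a power of $T$ and a unit. Consequently
\begin{equation}\label{logder}
v\bigl(\partial(h^p)/h^p\bigr)=1+v(\partial h/h)\ge1\qquad\text{for all }h\in K^\times.
\end{equation}
In particular, $T$ is not a $p$-th power in $K$.

We claim that
\begin{equation}\label{small}
v(\partial\Theta/\Theta+j)<1\qquad\text{for all }j\in\Z.
\end{equation}
If $p=2$, we may take $\Theta=1+T$, so that $\partial\Theta/\Theta=T/(1+T)$. The valuation in \eqref{small} is then $0$ or $r$. Now let $p$ be odd, and put $\pi=\zeta_1-1$. The elements $1-\zeta_1^iT$ and $1-T$ are units, and
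$$\frac{\zeta_1^iT}{1-\zeta_1^iT}\equiv\frac{T}{1-T}+\frac{i\pi T}{(1-T)^2}\pmod{\pi^2T}.$$
We have $\sum a_i\equiv0$ and $\sum ia_i\equiv-1$ modulo $p$, and $\pi^2$ divides $p$. Hence
$$\frac{\partial\Theta}{\Theta}=-\sum_{i=1}^{p-1}a_i\frac{\zeta_1^iT}{1-\zeta_1^iT}\equiv\frac{\pi T}{(1-T)^2}\pmod{\pi^2T}.$$
This element has valuation $r+1/(p-1)$, which lies strictly between $0$ and $1$. The claim follows.

By \eqref{logder} and \eqref{small}, none of the elements $\Theta T^j$ is a $p$-th power in $K$. The strict henselization of $\OQ(s)$ is $K(s)$, which is obtained from $K$ by adjoining a root of $T$. It is thus cyclic over $K$, and its only possible subextension of degree $p$ is $K(T^{1/p})$. By Kummer theory, $\Theta$ is not a $p$-th power in $K(s)$. This proves ii).

For iii), let $v$ be a vertical valuation on $\Omega=F^{\ab}\OQ$, with value group $\Gamma\supseteq\Q$ and residue field $\omega\supseteq\OF$. Since $\Omega$ is algebraic over $F$, the group $\Gamma/v(F^\times)$ is torsion and $\omega$ is algebraic over the residue field of $F$. Abhyankar's inequality reads
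$$\operatorname{tr.deg}(\omega/\OF)+\dim_\Q\bigl((\Gamma/\Q)\otimes\Q\bigr)\le1.$$
If both terms vanish, then $\omega=\OF$ and $\Gamma=\Q$, and we are done.

Suppose that the first term is $1$, so that $\Gamma=\Q$. Choose $s\in F$ with $v(s)=0$ and $\bar s$ transcendental over $\F_p$. Let $E_n$ be the extension of $\OQ(s)$ cut out by $\chi_n(s)$. It is contained in $\Omega$, because the character is defined over $\Q(s)\subseteq F$. By ii) and Theorem \ref{stability}, its residue field is purely inseparable of degree $p^n$ over $\OF(\bar s)$, and so equals $\OF(\bar s^{1/p^n})$. Thus $\omega$ is an algebraic extension of the perfect closure of $\OF(\bar s)$, and is perfect.

Suppose finally that the second term is $1$, so that $\omega=\OF$. Choose $s\in F^\times$ with $v(s)\notin\Q$. For each $n$ there are integers $a\ge1$ and $b$ with
$$0<av(s)+b<\frac1{2p^{n-1}}.$$
Let $E_n\subseteq\Omega$ be the extension of $\OQ(s)$ cut out by $\chi_n(p^bs^a)$. By ii) and Theorem \ref{stability}, its value group contains $\Q+\Z v(s)$ with index $p^n$, and so equals $\Q+p^{-n}\Z v(s)$. Thus $\Gamma$ contains the $p$-divisible group $\Q+\Z[1/p]v(s)$ with torsion quotient, and is $p$-divisible.
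\end{proof}

\begin{proof}[Proof of Theorem \ref{abthm}]
A class in $\Br(F)$ comes from a subfield $F_0$ that is finite over $\Qp(x)$, and $F_0^{\ab}\subseteq F^{\ab}$. We may therefore assume that $F$ is finite over $\Qp(x)$. By Theorem \ref{tame}, it remains to treat a class $\alpha\in\Br(F)\{p\}$. By Proposition \ref{hasse}, it is enough to show that $\alpha$ vanishes over $M=(F^{\ab})_v$ for every horizontal or vertical valuation $v$ of $F^{\ab}$.

Let $v$ be vertical. Then $M$ contains $\mu_{p^\infty}$, and $M\OQ$ is an algebraic extension of $F^{\ab}\OQ$. It is saturated by Proposition \ref{covers}, so $\Br(M)\{p\}=0$ by Proposition \ref{vanishing}.

Let $v$ be horizontal. Denote by $w$ its restriction to $F$, by $\kappa\subseteq F_w$ the residue field and by $\varpi$ a uniformizer. Since $\kappa$ has characteristic zero, Witt's decomposition \cite[\S XII.3]{serre2} allows us to write the image of $\alpha$ in $\Br(F_w)$ as
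$$\beta+(\psi,\varpi),\qquad\beta\in\Br(\kappa)\{p\},\quad\psi\in X(\kappa)\{p\}.$$
The field $M$ contains both $F_w$ and $F^{\ab}$. As $\kappa$ is a local field, $\beta$ is split by a cyclotomic extension of $\kappa$, and hence by $M$. By Lemma \ref{lifting}, $\psi$ agrees over $F_w$ with a character of $G_F$, so it becomes trivial over $M$. Hence $M$ splits $\alpha$.
\end{proof}

\begin{corollary}\label{closed}
Let $F$ be an algebraic extension of $\Qp(x)$ and let $\ell$ be a prime. Every element of $\Br(F)\{\ell\}$ is split by an abelian extension of $\ell$-power degree. In particular, if $\Br(F)\{\ell\}\ne0$, then $F$ has a cyclic extension of degree $\ell$.
\end{corollary}

\begin{proof}
Let $E/F$ be a finite abelian splitting field and let $E'$ be its maximal subextension of $\ell$-power degree. Since $[E:E']$ is prime to $\ell$, the map $\Br(E')\{\ell\}\to\Br(E)$ is injective.
\end{proof}

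\section{Radical extensions}\label{radical}

For radical extensions, the results of section \ref{local} give more than the splitting of classes from the base field. For a field $F$ and a prime $\ell$, let $R_\ell(F)$ be the field generated over $F$ by all roots of the polynomials $Y^{\ell^n}-a$, with $a\in F$ and $n\ge1$. The following is Theorem \ref{mainrad}.

\begin{theorem}\label{radthm}
Let $F$ be an algebraic extension of $\Qp(x)$. For every prime $\ell$ we have $\cd_\ell R_\ell(F)\le1$.
\end{theorem}

\begin{proof}
By \cite[\S II.2.3]{serre}, we must show that $\Br(L)\{\ell\}=0$ for every finite extension $L$ of $R_\ell(F)$. By Proposition \ref{hasse}, it suffices to show that $\Br(L_v)\{\ell\}=0$ for every horizontal or vertical valuation $v$ of $L$. The value group of $L$ contains $v(F^\times)\otimes\Z[1/\ell]$ with torsion quotient, so it is $\ell$-divisible. Note also that $\mu_{\ell^\infty}\subseteq L$.

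Suppose that $\ell=p$ and that $v$ is vertical. The residue field of $L$ is algebraic over the perfect closure of that of $F$. Hence $L_v$ is saturated, and Proposition \ref{vanishing} applies.

In all other cases the residue field $\lambda$ of $L$ has characteristic different from $\ell$. Since the value group is $\ell$-divisible, the inertia group of $L_v$ has order prime to $\ell$, and $\cd_\ell L_v=\cd_\ell\lambda$. If $v$ is horizontal, then $\lambda$ is algebraic over $\Qp(\mu_{\ell^\infty})$, whose degree over $\Qp$ is divisible by $\ell^\infty$. If $v$ is vertical, then $\lambda$ has transcendence degree at most one over $\F_p(\mu_{\ell^\infty})$, a field of $\ell$-cohomological dimension zero. In both cases $\cd_\ell\lambda\le1$ by \cite[\S II.3.3 and \S II.4.2]{serre}, so $\Br(L_v)\{\ell\}=0$.
\end{proof}

When all roots of unity are present, we obtain an analogue of Shafarevich's conjecture on the absolute Galois group of $\Q^{\ab}$. The passage from projectivity to freeness is Harbater's.

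\begin{corollary}\label{free}
Let $k$ be an algebraic extension of $\Qp^{\ab}$, and let $F$ be the function field of a smooth projective curve over $k$. The absolute Galois group of $F^{\ab}$ is a free profinite group.
\end{corollary}

\begin{proof}
The field $F^{\ab}$ contains $R_\ell(F)$ for every $\ell$, so its absolute Galois group is projective by Theorem \ref{radthm}. The field $k$ is henselian, hence large. It is proved in \cite{har} that $G_F$ is then quasi-free, and that the commutator subgroup of a quasi-free group is quasi-free. A projective quasi-free group is free by \cite{hs}.
\end{proof}

\subsection{Examples}

We finish by writing out the first of the characters $\chi_n$, and by showing that two natural strengthenings of Theorem \ref{abthm} fail.

\subsubsection*{Example 1}

For $p=2$, the character $\chi_1(t)$ cuts out $\Q(t,\sqrt{1+t})$. By Proposition \ref{covers}, the character $\chi_2(t)$ cuts out a cyclic quartic extension containing $\sqrt{1+t^2}$, in accordance with the classical criterion on sums of two squares. In general, $\chi_n(t)$ cuts out a cyclic extension of degree $2^n$ containing $\sqrt{1+t^{2^{n-1}}}$. After extending the constants to $\overline{\Q}_2$, its residue field above the monomial valuation with $v(t)=0$ is $\overline{\F}_2(\bar t^{\,1/2^n})$. The same residue field arises from $\Q(t^{1/2^n})$, which is not Galois over $\Q(t)$ for $n\ge2$.

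\subsubsection*{Example 2}

Abelian extensions of the constants do not suffice. Let $\kappa=\Qp(a)$ be a non-trivial finite extension of $\Qp$. It has $[\kappa:\Qp]+1\ge3$ independent $\Z_p$-extensions, while $\Qp$ has two. Hence some $\psi\in X(\kappa)\{p\}$ remains non-trivial over $\kappa\Qp^{\ab}$. The class
$$\Cor_{\kappa(x)/\Qp(x)}(\psi,x-a)$$
has residue $\psi$ at the closed point defined by $a$, so it is still ramified over $\Qp^{\ab}(x)$.

\subsubsection*{Example 3}

For $F=\Qp(x)$, we have $\Br(F^{\ab})\{p\}\ne0$. Let $m$ be the number of roots of unity in $\Qp$, and choose $n$ with $p^n>m^2$. Consider the character $\psi=(p)_n\in X(\Qp^{\ab})$. The group $\rH^1(\Gal(\Qp^{\ab}/\Qp),\mu_{p^n})$ is killed by $m$. If $m\psi$ were zero, then $p^{m^2}$ would therefore be a $p^n$-th power in $\Qp$, which it is not.

Let $v$ be a valuation of $F^{\ab}$ above the point $x=0$. The henselization of $F$ at this point has absolute Galois group $\widehat{\Z}(1)\rtimes G_{\Qp}$, whose abelianization is $\mu_m\times\Gal(\Qp^{\ab}/\Qp)$. It follows that $v$ is discrete, with residue field $\Qp^{\ab}$ and ramification index $e$ dividing $m$. The class $(\psi,x)\in\Br(F^{\ab})$ has residue $e\psi\ne0$ at $v$.

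\end{document}
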